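\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{situation}[theorem]{Situation}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\ol}{\overline}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\eps}{\varepsilon}

\title{Small points and greatest common divisors of units on curves of bounded Euler characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $u_1,u_2$ be units on a smooth affine curve in characteristic zero, multiplicatively independent modulo constants. Corvaja and Zannier bounded the number of common zeros of $u_1-1$ and $u_2-1$ in terms of the Euler characteristic of the curve and the degrees of the units. We show that the Euler characteristic alone bounds this number, for curves of any genus. The same holds for the number of torsion points on a curve in a torus, and for the multiplicities of its singular points. These bounds follow from a uniform Bogomolov theorem in which neither the number of exceptional points nor the constant in the height gap depends on the degrees.
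\end{abstract}

\tableofcontents

\section{Introduction}

Let $C$ be a smooth projective connected curve of genus $g$ and let $S\subset C$ be finite. Put $\chi(C,S)=2g-2+\#S$. We call two units $u_1,u_2$ on $C\setminus S$ \emph{independent} if no monomial $u_1^{n_1}u_2^{n_2}$ with $(n_1,n_2)\ne(0,0)$ is constant. They map $C\setminus S$ to a curve in $\mathbb G_m^2$, whose degree can be arbitrarily large while $\chi(C,S)$ stays fixed. We ask how many points of $C\setminus S$ can map to the origin, to torsion points, or to points of small height.

Suppose that everything is defined over $\Qb$, and write $h$ for the absolute logarithmic Weil height. For $p\in C\setminus S$ put
\[
\hgt(p)=\sup_u\frac{h(u(p))}{\deg u},
\]
where $u$ runs over the non-trivial monomials in $u_1,u_2$. Let $\mu$ be the essential minimum of $\hgt$, that is, the infimum of those $t$ for which infinitely many points satisfy $\hgt(p)\le t$. Our main result is the following.

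\begin{theorem}\label{main}
For every integer $\chi$ there exist $\eps>0$ and $N$ with the following property. If $\chi(C,S)\le\chi$ and $u_1,u_2$ are independent units on $C\setminus S$, all defined over $\Qb$, then at most $N$ points $p\in C\setminus S$ satisfy
\[
\hgt(p)\le\eps\max(1,\mu).
\]
\end{theorem}

The threshold is optimal up to the value of $\eps$, since infinitely many points lie below any threshold exceeding $\mu$. We draw two consequences over $\mathbb C$, with the same $N=N(\chi)$.

\begin{corollary}\label{gcd}
Let $u_1,u_2$ be independent units on a complex curve $C\setminus S$ with $\chi(C,S)\le\chi$. There are at most $N$ points at which both $u_1$ and $u_2$ are roots of unity, and
\[
\sum_{p\in C\setminus S}\min\bigl(\operatorname{ord}_p(u_1-1),\operatorname{ord}_p(u_2-1)\bigr)\le N+\chi .
\]
\end{corollary}

\begin{corollary}\label{torus}
Let $Z\subset\mathbb G_{m,\mathbb C}^n$ be a closed irreducible curve which is not a translate of a subtorus, and whose normalisation has Euler characteristic at least $-\chi$. Then $Z$ contains at most $N$ torsion points, and every point of $Z$ has multiplicity at most $N+\chi$.
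\end{corollary}

\subsection{Earlier work}

Ailon and Rudnick \cite{AR} bounded $\gcd(f_1^n-1,f_2^n-1)$ independently of $n$, for fixed independent polynomials $f_1,f_2$. When the units range over a fixed group with generators independent modulo constants, one is in the setting of Bombieri, Masser and Zannier \cite{BMZ}. For arbitrary $(C,S,u_1,u_2)$, Corvaja and Zannier \cite[Corollary 2.3]{CZ} bounded the sum in Corollary \ref{gcd} by a constant times $(\chi\deg u_1\deg u_2)^{1/3}$. For curves of bounded geometric genus in abelian varieties, Dolce and Zucconi \cite{DZ} recently obtained multiplicity and gcd bounds which are polylogarithmic in the degree.

In the uniform Manin--Mumford and Bogomolov theorems for tori \cite{BS,BZ} and semiabelian varieties \cite{HLY}, the number of exceptional points is bounded in terms of the degree. The genus suffices for a curve in its own jacobian, by work of Dimitrov--Gao--Habegger, K\"uhne and Yuan \cite{DGH,Kuh,Yuan}. Theorem \ref{main} is a gap principle of the same kind, holding uniformly for all two-dimensional toric quotients of the generalised jacobian.

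The Zilber--Pink conjecture for a fixed abelian variety is the subject of the recent preprint \cite{OAI}. We use a device which appears there: a point whose coordinates have heights of very different sizes is replaced by a point on a product, with one factor for each size, and one then argues with the index of a small section as in Vojta's method.

Proofs of the Zilber--Pink conjecture for mixed Shimura varieties have since been announced; see the accounts in \cite{Smith,ZP}. We expect that Corollary \ref{gcd} can also be deduced from that conjecture, whereas the points counted by Theorem \ref{main} need not lie on any proper special subvariety. No case of the conjecture is used below.

Our constants are ineffective. In particular, the bound of \cite{CZ} is not superseded when $\chi$ grows with the degrees. We also do not prove the analogue of Theorem \ref{main} for maps to abelian varieties.

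\subsection{The case of a double cover}

The following example shows the main difficulty. Fix a curve $C'$ with independent units $u_1',u_2'$. Let $\pi\colon C\to C'$ be a double cover whose branch points have very large height $\eta$. Take $u_i=(u_i'\circ\pi)^Mu_i''$, where the $u_i''$ have bounded degree and $M$ is comparable to $\eta$. Then $\mu$ is bounded, but the usual Arakelov-theoretic count of $N$ small points on $C$ has an error of size $\eta/N$. It gives no uniform bound on $N$.

Instead we send $p$ to $(\pi(p),p)\in C'\times C$, and use the functions $u_i'(x)^Mu_i''(y)$ on this surface. Their degree is large only in the direction where the height is small, so the two factors contribute comparable errors. Dyson's lemma makes those errors negligible once $N$ is large. We deduce that there are small points on most fibres $C'\times\{q\}$ with $\pi(q)$ of bounded height. This forces the $u_i''$ to come from $C'$, up to constants and taking roots.

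\subsection{The general case}

In general no cover is given to us, and the curve varies in moduli. We find the cover in Section \ref{sec:moduli}, from a height inequality for the local N\'eron pairings on moduli spaces of pointed curves. Section \ref{sec:products} contains the argument on a product of curves.

In Section \ref{sec:proof} we sort the branch points and punctures by height. This produces a tower of covers and a decomposition of the divisors of $u_1,u_2$. The pieces need not be principal, which is why we work throughout with N\'eron functions instead of rational functions.

\section{N\'eron functions and heights}

Sums $\sum_v$ run over the places of a sufficiently large number field, weighted so that the product formula holds and the archimedean places have total weight $1$. Arithmetic intersection numbers are normalised in the same way. We put $h(\infty)=0$. The letter $A$ denotes a positive real constant, which may change from line to line.

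\subsection{Adelic divisors}

We use adelic $\Q$-divisors and $\Q$-line bundles on quasi-projective varieties, in the sense of Yuan and Zhang \cite{YZ}. The geometric part of $\ol L$ is written $L$. An adelic divisor is effective if its Green function is non-negative. We need the following facts.

\begin{enumerate}
\item[(A1)] The height of an adelic line bundle is at most $A(h_B+1)$, where $h_B\ge0$ is an ample height on a projective closure of the variety. If the geometric part is big, the height is bounded below on a dense open subset \cite[\S5.3]{YZ}.
\item[(A2)] Intersection numbers of nef adelic divisors are non-negative, and do not decrease when a factor is replaced by a larger nef divisor. For nef $L,M$ in dimension $d$ we have $\operatorname{vol}(L-M)\ge L^d-dL^{d-1}M$, both geometrically and arithmetically \cite[\S5.2]{YZ}.
\item[(A3)] The geometric intersection number of nef adelic line bundles is the integral of the product of their curvature forms \cite{Guo}.
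\item[(A4)] Let $\ol D=(D,g)$ and $\ol E$ be nef on a projective curve. Then
\[
\ol D\cdot\ol E=h_{\ol E}(D)+\sum_v\int g_v\,c_1(\ol E)_v .
\]
If $\deg D>0$, the essential minimum of $h_{\ol D}$ is at most $\ol D^2/\deg D$ \cite{Zhang}.
\end{enumerate}

\begin{lemma}\label{max}
Let $g_1,g_2$ be the Green functions of two nef adelic divisors on a quasi-projective variety $U$, with the same underlying divisor on $U$. Then $\max(g_1,g_2)$ is the Green function of a nef adelic divisor, which comes from a model if the two given ones do. This remains true if at the archimedean places we use $\log(e^{g_1}+e^{g_2})$ instead of the maximum.
\end{lemma}

\begin{proof}
Suppose first that $g_1,g_2$ come from divisors $\ol D_1,\ol D_2$ on a projective model. Clear denominators and blow up the fractional ideal $\mathcal O(D_1)+\mathcal O(D_2)$. It becomes an invertible sheaf $\mathcal O(D)$, and the maximum is a Green function for $D$. The divisors $\ol D-\ol D_1$ and $\ol D-\ol D_2$ are effective with disjoint supports. So on each integral curve, $\ol D$ has degree at least that of one of the $\ol D_i$.

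Both archimedean operations preserve plurisubharmonicity, and the second exceeds the first by a continuous function on the blowup. Both are $1$-Lipschitz and commute with adding a common function to $g_1,g_2$. The general case follows by taking limits.
\end{proof}

\subsection{N\'eron functions}

Let $C/\Qb$ be a smooth projective curve and let $c=\sum c_s s$ be a real divisor of degree zero. Put $|c|=\sum|c_s|$.

The \emph{N\'eron function} $G_c=(G_{c,v})_v$ is defined up to an additive constant at each place. It is linear in $c$, commutes with pullback, and equals $-\log|f|_v$ when $c=\dv f$. It is harmonic away from the support of $c$. At a finite place it is therefore constant on every open disc avoiding the support.

Writing $G_c(p,q)=G_c(p)-G_c(q)$, we have
\[
\sum_vG_{c,v}(p,q)=-\langle c,p-q\rangle ,
\]
where $\langle\,,\rangle$ is the N\'eron--Tate pairing. We write $\|c\|^2=\langle c,c\rangle$. Pullback and pushforward are adjoint for this pairing.

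Suppose that $c$ is rational and $G_c$ is normalised to vanish at a point $p$. Then $(c,G_c)$ comes from a model and has zero curvature at every place. Its height at any $x\in C$ is $-\langle c,x-p\rangle$.

\begin{definition}
For $p,q$ outside the support of $c$ we put
\[
H_c(p,q)=\sum_v|G_{c,v}(p,q)| .
\]
\end{definition}

This is a seminorm in $c$ and a pseudometric in $(p,q)$, and $H_{\dv f}(p,q)=2h(f(p)/f(q))$.

\subsection{Families of curves}\label{families}

Let $\mathcal C\to B$ be a family of smooth projective curves with finitely many disjoint sections, over a smooth quasi-projective variety. Let $e$ be a rational combination of the sections, of degree zero. Pulling back the invariant extension of a symmetric ample bundle on the jacobian \cite[\S6.1]{YZ} gives a nef adelic line bundle $\ol\Theta(e)$ on $B$. It is quadratic in $e$, and its height function is $\|e\|^2$.

If $c$ and $e$ have disjoint supports, then
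\begin{equation}\label{poincare}
\ol\Theta(c+e)\cong\ol\Theta(c)+\ol\Theta(e)-2\ol G_c(e),
\end{equation}
where $\ol G_c(e)$ is the zero divisor on $B$ with Green function $G_c(e)$. This is the identification of the Deligne pairing with the Poincar\'e bundle, which is an isometry at every place \cite{MB}.

The curvature of $\ol\Theta(e)$ is the \emph{Betti form} $\beta(e)$; see \cite[\S2]{DGH}. It is smooth, semipositive and quadratic in $e$, so it makes sense for real $e$. Locally, write a logarithm of $e$ as $x+\tau y$, with $\tau$ a period matrix and $x,y$ real. Then the kernel of $\beta(e)$ is that of $(dx,dy)$, and the level sets of $(x,y)$ are complex analytic.

\subsection{Orders of magnitude}

We will argue by contradiction with a sequence of curves, and it is convenient to treat such a sequence as a single object. Fix a non-principal ultrafilter on $\mathbb N$, and let $k={}^*\Qb$, ${}^*\Q$ and ${}^*\R$ be the ultrapowers.

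A curve over $k$ is given by a sequence of curves over $\Qb$. Heights and intersection numbers are computed term by term and lie in ${}^*\R$. Results over $\Qb$ are likewise applied term by term. A set given by a sequence of sets is called \emph{internal}. We use two standard principles:
\begin{itemize}
\item an internal set of finite numbers has a real bound;
\item an internal set containing all large ordinary integers contains an infinite integer.
\end{itemize}
We write $x=O(y)$ if $x/y$ is finite, $x=o(y)$ if it is infinitesimal, and $x\asymp y$ if $x=O(y)$ and $y=O(x)$. The words `real' and `rational' always refer to $\R$ and $\Q$.

For $\eta\ge1$ in ${}^*\R$ put
\[
k(\eta)=\{x\in k:h(x)=O(\eta)\},\qquad k^\circ(\eta)=\{x\in k:h(x)=o(\eta)\},
\]
the second only for infinite $\eta$. These are algebraically closed subfields of $k$ containing $\Qb$. Any finite subset of $k^\circ(\eta)$ lies in $k(\eta')$ for some $\eta'=o(\eta)$.

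\begin{lemma}\label{upper}\leavevmode
\begin{enumerate}
\item Suppose that $C$, $p$, $q$ and the support of $c$ are defined over $k(\eta)$, where $c$ has coefficients in ${}^*\R$. Then $\|c\|^2=O(|c|^2\eta)$ and $H_c(p,q)=O(|c|\eta)$.
\item Let $z\colon C\to\PP$ be a finite map over $k$ with branch values in $\PP(k(\eta))$. Then $(C,z)$ is defined over $k(\eta)$, as is every point lying over $\PP(k(\eta))$. There is a constant $A$ such that, for all $x,x'\in C(k)$,
\[
\|x-x'\|^2\le A\bigl(\eta+h(z(x))+h(z(x'))\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume $c=s-s'$. The data are the fibre of a family over a smooth affine $\Qb$-variety $B$ at a point of $B(k(\eta))$. By \eqref{poincare} and Lemma \ref{max}, both quantities are heights of adelic line bundles on $B$. Now apply (A1).

(2) The \'etale fundamental group of a curve in characteristic zero is unchanged by an extension of algebraically closed fields, which gives the first assertion. By (1), the ratio of $\|x-x'\|^2$ to $\eta+h(z(x))+h(z(x'))$ is always finite. These ratios form an internal set.
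\end{proof}

\section{A height inequality on moduli of pointed curves}\label{sec:moduli}

\begin{definition}
A \emph{pair} on a curve $C$ consists of two linearly independent real divisors $a,b$ of degree zero. Its \emph{support} $S$ is the union of their supports. A pair is \emph{primitive} if it is not the pullback of a pair along a map of degree greater than $1$.
\end{definition}

Note that $\#S\ge3$, so $\chi(C,S)\ge1$. Pulling back along a map of degree $e$ multiplies $\chi$ by at least $e$. Hence every pair is the pullback of a primitive one. Primitivity is unaffected by extension of the algebraically closed ground field, by specialisation.

\begin{situation}\label{sitB}
Let $B/\Qb$ be a smooth irreducible affine variety of dimension $n\ge1$. Let $\mathcal C\to B$ be a family of smooth projective curves with disjoint sections $s\in S$ and $p_0,\dots,p_\chi$, where $\chi=2g-2+\#S$. Assume that the map from $B$ to the moduli space of pointed curves is quasi-finite. Let $a,b\in\R^S$ define a primitive pair with support $S$ on the geometric generic fibre. Write $r$ for the maximal rank of $\beta(a)+\beta(b)$ on $B(\mathbb C)$.
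\end{situation}

\begin{lemma}\label{nondeg}
In Situation \ref{sitB} there is a point at which $\beta(a)+\beta(b)$ has rank $r$ and the form
\[
\beta(a)+\beta(b)+\sum_{c\in\{a,b\}}\sum_{i=1}^{\chi}\sqrt{-1}\,\partial G_c(p_i,p_0)\wedge\bar\partial G_c(p_i,p_0)
\]
is positive definite.
\end{lemma}

\begin{proof}
Suppose not. In the open set where the rank is $r$, choose a point $t_0$ which is generic over $\Qb$. The Betti coordinates of $a$ and $b$ cut out a complex submanifold $F$ through $t_0$, whose tangent spaces are the kernels of $\beta(a)+\beta(b)$.

\medskip\noindent\textbf{Step 1: Two proportional closed forms.}
Let $c\in\{a,b\}$. The form $\beta(c)$ vanishes on $F$. By Cauchy--Schwarz, so does the mixed Betti form of $c$ with any other divisor, after any base change.

Apply \eqref{poincare} over $\mathcal C$, with $e=x-p_0$ and $x$ the tautological section. We see that $G_c(x,p_0)$ is pluriharmonic on $\mathcal C_F\setminus S$. So $\omega_c=-2\partial G_c(x,p_0)$ is a closed holomorphic one-form there. It has logarithmic poles, with residue $c_s$ along $s$, and $p_0^*\omega_c=0$.

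The forms $p_i^*\omega_c$ are locally differentials of holomorphic functions on $F$. By assumption they have a non-zero common kernel at every point. Thus there is a non-constant holomorphic map $(T,0)\to(F,t_0)$ from a disc along which they all vanish.

On the surface $\mathcal C_T$ write $\omega_a\wedge\omega_b=dt\wedge\varphi$. Here $\varphi$ is a section of $\Omega_{\mathcal C_T/T}(S)$, which has degree $\chi$ on the fibres. Both $\omega_a$ and $\omega_b$ kill the tangent lines to the $\chi+1$ sections $p_i$, so $\varphi$ vanishes along these sections. Hence $\omega_a\wedge\omega_b=0$.

\medskip\noindent\textbf{Step 2: The family over $T$ is constant.}
We argue as in the theorem of Castelnuovo and de Franchis. Write $\omega_a=\gamma\omega_b$. The meromorphic function $\gamma$ is non-constant on each fibre, because $a,b$ are independent. As the forms are closed, we get $\omega_b=\delta\,d\gamma$ for a meromorphic function $\delta$, and $d\delta\wedge d\gamma=0$.

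Near a general point of $\mathcal C_0$, the functions $t,\gamma$ are coordinates and $\delta$ depends only on $\gamma$. So the irreducible polynomial relation between $\gamma$ and $\delta$ on $\mathcal C_0$ holds on all of $\mathcal C_T$. Let $Z$ be the smooth projective curve it defines. We obtain non-constant maps $\psi_t\colon\mathcal C_t\to Z$, and $\omega_a,\omega_b$ are the pullbacks of the forms $\gamma\delta\,d\gamma$ and $\delta\,d\gamma$ on $Z$.

Taking residues, $(a,b)$ is the pullback along each $\psi_t$ of a fixed pair on $Z$. By primitivity $\psi_0$ is an isomorphism. Comparing Euler characteristics, so is every $\psi_t$. Finally, $\delta\,d\gamma$ pulls back to zero along $t\mapsto\psi_t(p_i(t))$, so this map is constant. The pointed curves over $T$ thus fall into countably many isomorphism classes, contradicting quasi-finiteness.
\end{proof}

The next proof uses Siu's inequality with a parameter, as in \cite{Hab,DGH}.

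\begin{proposition}\label{descent}
Let $\eta$ be infinite. Let $(a,b)$ be a primitive pair with support $S$ on a curve $C$, and let $p_0,\dots,p_\chi$ be distinct points outside $S$, where $\chi=\chi(C,S)$. Suppose that all of these are defined over $k(\eta)$, and that
\[
\|c\|^2=o(\eta),\qquad H_c(p_i,p_0)=o(\eta)\qquad(c\in\{a,b\},\ 1\le i\le\chi).
\]
Then $(C,S,p_0,\dots,p_\chi)$ is defined over $k^\circ(\eta)$.
\end{proposition}

\begin{proof}
The pointed curve is defined over a finite extension of its field of moduli over $\Qb$. If this field is $\Qb$ we are done. Otherwise the curve is the fibre of a family as in Situation \ref{sitB} at a generic point $t\in B(k(\eta))$. Let $\ol M$ be $\mathcal O(1)$ with the Fubini--Study metric on a projective closure of $B$. We must show that $h_{\ol M}(t)=o(\eta)$.

Let $\ell$ be a positive integer. Let $a',b'\in\Q^S$ have degree zero, with $d=|a-a'|+|b-b'|\le1$. For $c\in\{a',b'\}$ and $e_i=(p_i-p_0)/\ell$, formula \eqref{poincare} gives
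\[
\ol\Theta(\ell c\pm e_i)\cong\ell^2\,\ol\Theta(c)+\ol\Theta(e_i)\mp2\ol G_c(p_i-p_0).
\]
Take the smoothed maximum of these two nef bundles, as in Lemma \ref{max}, and add $\ol\Theta(e_i)$. Let $\ol L$ be the sum of the results over all $c$ and $i$. It is nef. Lemma \ref{upper} and our hypotheses give
\begin{equation}\label{hL}
h_{\ol L}(t)\le A(\ell^{-2}+\ell^2d^2+d)\,\eta+o(\eta),
\end{equation}
with $A$ independent of $\ell,a',b'$.

We bound $L^n$ from below. Since $\beta(\ell c)\le2\beta(\ell c\pm e_i)+2\beta(e_i)$, the summand indexed by $(c,i)$ has curvature at least
\[
\tfrac12\ell^2\beta(c)+\phi(G)\sqrt{-1}\,\partial G\wedge\bar\partial G,\qquad G=G_c(p_i,p_0),
\]
for a fixed positive continuous function $\phi$. This form depends continuously on $c$. Integrate over a small ball around the point given by Lemma \ref{nondeg}. By (A3) there is a constant $\kappa_1>0$, independent of $\ell$, such that $L^n\ge\kappa_1\ell^{2r}$ whenever $d$ is small enough in terms of $\ell$.

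Next we bound $L^{n-1}M$ from above. The Green functions $|G_c(p_i,p_0)|$ are dominated by a fixed multiple of $\sum_{s,s'}|G_{s-s'}(p_i,p_0)|$. So, up to linear equivalence,
\[
L\le\chi\ell^2(\Theta(a')+\Theta(b'))+AM
\]
with $A$ independent of $\ell,a',b'$. By (A2) and (A3),
\[
L^{n-1}M\le\int\bigl(\chi\ell^2(\beta(a')+\beta(b'))+Ac_1(\ol M)\bigr)^{n-1}\wedge c_1(\ol M).
\]
The right side is a polynomial in $\ell^2,a',b'$. At $(a',b')=(a,b)$ it has degree at most $r$ in $\ell^2$. Hence $L^{n-1}M\le\kappa_2\ell^{2r}$ for $d$ small enough in terms of $\ell$, with $\kappa_2$ independent of $\ell$.

Fix a positive rational number $\kappa<\kappa_1/(n\kappa_2)$. Then $L-\kappa M$ is big by (A2). As $t$ is generic, (A1) gives $\kappa h_{\ol M}(t)\le h_{\ol L}(t)+O(1)$. In \eqref{hL} take first $\ell$ large and then $d$ small. We conclude that $h_{\ol M}(t)=o(\eta)$.
\end{proof}

\section{Small points on products of curves}\label{sec:products}

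\subsection{Three tools}

The first is Dyson's lemma in the form of Esnault and Viehweg \cite[Theorem 0.4]{EV}. Fix integers $\nu_0\ge\dots\ge\nu_m\ge1$. The \emph{index} of a power series $\sum f_\alpha\zeta^\alpha$ in $m+1$ variables is the minimum of $\sum_j\alpha_j/\nu_j$ over the $\alpha$ with $f_\alpha\ne0$. Let $V(t)$ be the volume of $\{\xi\in[0,1]^{m+1}:\sum\xi_j\le t\}$.

Suppose that a non-zero polynomial, of degree at most $\nu_j$ in the $j$th variable, has indices $t_1,\dots,t_N$ at $N\ge2$ points, any two of which differ in every coordinate. Then
\begin{equation}\label{dyson}
\sum_{i=1}^NV(t_i)\le\prod_{j=0}^m\Bigl(1+(N-2)\sum_{l>j}\frac{\nu_l}{\nu_j}\Bigr).
\end{equation}

The second is a theorem of Dwork and Robba \cite{DR}. A finite \'etale cover of degree at most $e$ of an open disc of radius $r$ over $\mathbb C_p$ splits over the concentric open disc of radius $\rho(e,p)\,r$. Here $\rho(e,p)>0$, and $\rho(e,p)=1$ when $p>e$.

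The third controls N\'eron functions at archimedean places.

\begin{lemma}\label{bloch}
There is an absolute constant $A$ with the following property. Let $c$ be a real divisor of degree zero on a compact Riemann surface, and embed the unit disc holomorphically in the complement of its support. Then $|G_c(\zeta)-G_c(0)|\le A|c||\zeta|$ for $|\zeta|\le1/2$.
\end{lemma}

\begin{proof}
By Stokes' theorem, the integral of $|{*dG_c}|$ over a regular level set of $G_c$ is $\pi|c|$. On the disc write $G_c=\operatorname{Re}\varphi$ with $\varphi$ holomorphic, and let $|\zeta|\le1/2$. By Bloch's theorem, $\varphi$ maps some subdomain biholomorphically onto a disc of radius at least $|\varphi'(\zeta)|/A$. A vertical chord of this disc corresponds to part of a level set, along which the integral of $|{*dG_c}|$ is the length of the chord. Thus $|\varphi'(\zeta)|\le A|c|$.
\end{proof}

\subsection{Bounding the self-intersection}

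\begin{situation}\label{sitX}
Let $\Lambda>0$ and $\eta_0,\dots,\eta_m\ge1$ lie in ${}^*\R$, with $\eta_{j-1}=o(\eta_j)$. For $0\le j\le m$ suppose we are given:
\begin{itemize}
\item a finite map $z_j\colon C_j\to\PP$ of curves over $k$;
\item a finite set $\Sigma_j\subset\PP(k(\eta_j))$ containing $0$, $\infty$ and the branch values;
\item ${}^*\Q$-divisors $a_j,b_j$ of degree zero supported over $\Sigma_j$, and a weight $w_j\in{}^*\Q_{>0}$, with $|a_j|,|b_j|,w_j=O(\Lambda/\eta_j)$;
\item a point $y_j\in C_j\setminus z_j^{-1}\Sigma_j$, at which we normalise $G_{a_j}$ and $G_{b_j}$ to vanish.
\end{itemize}
Let $\kappa\ge0$ in ${}^*\R$ be such that
\begin{equation}\label{nef}
|\langle c,x-y_j\rangle|\le\tfrac12w_jh(z_j(x))+\frac{\kappa}{2m+2}\qquad(c\in\{a_j,b_j\},\ x\in C_j).
\end{equation}
On $U=\prod_j(C_j\setminus z_j^{-1}\Sigma_j)$ let $\ol E_j$ and $\ol D$ be the adelic divisors with Green functions $\log^+|z_j|_v$ and
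\[
g_v=\Bigl|\sum_jG_{a_j,v}(x_j)\Bigr|+\Bigl|\sum_jG_{b_j,v}(x_j)\Bigr|+\sum_jw_j\log^+|z_j|_v+\kappa1_{v\mid\infty}.
\]
\end{situation}

The function $g$ is a maximum over four choices of signs. For each choice we get a sum of divisors pulled back from the $C_j$. These have semipositive curvature, and non-negative heights by \eqref{nef}. By Lemma \ref{max}, $\ol D$ is nef and comes from a model of a blowup of $\prod C_j$. Each $\ol E_j$ is nef, and $\ol D-w_j\ol E_j$ is effective.

\begin{proposition}\label{product}
In Situation \ref{sitX}, let $p^{(1)},p^{(2)},\dots$ be infinitely many points of $U$ with $h_{\ol D}(p^{(i)})\le\theta$. Suppose that for each $j$ the numbers $z_j(p^{(i)})$ are distinct and have height at most $A\eta_j$, with $A$ independent of $i$. Then
\[
\ol D^{m+2}\le(m+2)\bigl(\theta+o(\Lambda)\bigr)D^{m+1}.
\]
\end{proposition}

\begin{proof}
Suppose that $\ol D^{m+2}>(m+2)(\theta+\delta\Lambda)D^{m+1}$ for a real $\delta>0$.

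\medskip\noindent\textbf{Step 1: A small section.}
Apply (A2) term by term, with $M$ a constant at infinity. We obtain $n\in{}^*\mathbb N$ and a non-zero regular function $f$ on $U$, of possibly infinite degree, such that
\begin{equation}\label{small}
\log|f|_v\le ng_v-n(\theta+\delta\Lambda)1_{v\mid\infty}
\end{equation}
at every place. Replacing $f$ by a power, we may assume $n\Lambda\ge\eta_m$.

The poles of $f$ along the divisors $\{x_j=s\}$ have order $O(n\Lambda/\eta_j)$. Take the norm of $f$ along $\prod z_j$, and clear denominators with powers of the $z_j-\sigma$ for $\sigma\in\Sigma_j\setminus\{\infty\}$. This gives a non-zero polynomial $F$ of degree at most $\nu_j=\lceil A_1n\Lambda/\eta_j\rceil$ in $z_j$, for some real $A_1$.

\medskip\noindent\textbf{Step 2: A point of small index.}
The $z_j$ are local coordinates on $U$, and $f$ is regular on the whole fibre of $\prod z_j$ through $p^{(i)}$. So the index of $f$ at $p^{(i)}$ is at most that of $F$ at its image.

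For finite $N$ the right side of \eqref{dyson} is less than $2$, since $\nu_l=o(\nu_j)$ for $l>j$. Given a real $\tau>0$, take $N>2/V(\tau)$. Then at some $p=p^{(i)}$ the function $f$ has a Taylor coefficient $f_\alpha\ne0$ with $\sum\alpha_j/\nu_j\le\tau$. In particular
\[
\sum_j\alpha_j\eta_j\le2A_1\tau n\Lambda .
\]

\medskip\noindent\textbf{Step 3: The product formula.}
Fix a real $0<\rho\le1/2$. Put $\rho_v=\rho$ at archimedean places, and let $\rho_v$ be the constant of Dwork and Robba at finite places. Set
\[
r_{j,v}=\rho_v\min\Bigl(1,\min_{\sigma\in\Sigma_j\setminus\{\infty\}}|z_j(p)-\sigma|_v\Bigr).
\]
Then $\sum_v\log(1/r_{j,v})\le A\eta_j+\log(1/\rho)$.

The open polydisc with radii $r_{j,v}$ around the image of $p$ lifts to a neighbourhood of $p$ in $U$. On this neighbourhood $g_v$ is constant if $v$ is finite. If $v$ is archimedean, then $g_v\le g_v(p)+A\rho\Lambda$ by Lemma \ref{bloch}, because $\eta_j\ge1$. Cauchy's inequality, \eqref{small} and the product formula for $f_\alpha$ give
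\[
0\le nh_{\ol D}(p)-n(\theta+\delta\Lambda)+An\rho\Lambda+\sum_j\alpha_j\bigl(A\eta_j+\log(1/\rho)\bigr).
\]
Hence $\delta\le A\bigl(\rho+\tau+\tau\log(1/\rho)\bigr)$, with $A$ independent of $\rho$ and $\tau$. Choosing $\rho$ and then $\tau$ small gives a contradiction.
\end{proof}

\subsection{Curves of bounded height}

\begin{lemma}\label{bounded}
Let $z\colon C\to\PP$ be a finite map over $k$. Let $\Sigma\subset\PP(k(1))$ be a finite set containing $0$, $\infty$ and the branch values. Let $a,b$ be ${}^*\Q$-divisors of degree zero supported over $\Sigma$, with finite coefficients and linearly independent standard parts, such that $\|a\|,\|b\|=o(1)$.

Then there is no infinite sequence of points $p_0,p_1,\dots$ with distinct values $z(p_i)\notin\Sigma$ such that $h(z(p_i))\le A$ and $H_a(p_i,p_0)+H_b(p_i,p_0)=o(1)$.
\end{lemma}

\begin{proof}
Suppose there is, and normalise the N\'eron functions at $p_0$. Fix rational numbers $t$ and $0<\eps<1$. Apply Proposition \ref{product} with $m=0$, $\Lambda=\eta_0=1$, the divisors $a+tb$ and $b$, and $w_0=\kappa=\eps$. Condition \eqref{nef} holds by Lemma \ref{upper}(2). We get $\ol D^2\le A\eps$ with $A$ independent of $\eps$. All terms in the formula (A4) for $\ol D^2$ are non-negative, so
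\begin{equation}\label{arch}
\sum_{v\mid\infty}\int_{C\setminus z^{-1}\Sigma}|G_{b,v}|\,dd^c|G_{a,v}+tG_{b,v}|=o(1).
\end{equation}

The differences of distinct elements of $(\Sigma\setminus\{\infty\})\cup\{z(p_0)\}$ have finite height. So there is a real $R$ such that, on a set of archimedean places of weight at least $1/2$, they all have absolute value in $[1/R,R]$. Choosing suitable terms of the sequence and suitable places, we obtain an ordinary sequence of complex data along which:
\begin{itemize}
\item the configuration $\Sigma\cup\{z(p_0)\}$ converges to a configuration of distinct points;
\item the coefficients of $a,b$ converge to their standard parts;
\item the integral in \eqref{arch} tends to $0$ for every rational $t$.
\end{itemize}

The marked covers of a given degree form a finite covering space of the configuration space, and normalised N\'eron functions vary continuously with them. Passing to a subsequence, we therefore get a limit curve carrying linearly independent divisors $a,b$. The functions $|G_a+tG_b|$ converge locally uniformly away from $z^{-1}\Sigma$. So on the limit curve the integral in \eqref{arch} vanishes for all rational $t$.

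The support of $dd^c|G_a+tG_b|$ is the whole zero set of $G_a+tG_b$. Hence $G_a/G_b$ takes no rational value on $\{G_b\ne0\}$, and so is locally constant there. Then the harmonic functions $G_a,G_b$ are proportional, contradicting the independence of $a,b$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Suppose that Theorem \ref{main} fails for some $\chi$. Taking a counterexample with $\eps=1/n$ and $n$ points for each $n$, we obtain a curve $(C,S)$ over $k$, units $u_1,u_2$ of possibly infinite degree, and an infinite internal set $P$ given by a sequence of finite sets. Every $p\in P$ satisfies $\hgt(p)=o(\max(1,\mu))$.

Choose a ${}^*\Q$-basis $a,b$ of the span of $\dv u_1$ and $\dv u_2$ whose standard parts $\mathbf a,\mathbf b\in\R^S$ are orthonormal. Then $\|a\|=\|b\|=0$. If a monomial $u$ has divisor $t_1a+t_2b$, then $\deg u\asymp|t_1|+|t_2|$. It follows that, for all $p,q\in C\setminus S$,
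\begin{equation}\label{compare}
A^{-1}|\hgt(p)-\hgt(q)|\le H_a(p,q)+H_b(p,q)\le A\bigl(\hgt(p)+\hgt(q)\bigr).
\end{equation}

\subsection{Constructing the tower}

Choose a map $C\to C'$ along which $(\mathbf a,\mathbf b)$ is the pullback of a primitive pair, with support $S'$. Let $k_0\subset k$ be the algebraic closure of the field of moduli of the pointed curve $(C',S')$. Choose a non-constant function $z$ on $C'$ defined over $k_0$. We also write $z$ for its pullbacks, and we use the same letter for a point of $C$ and for its images.

Let $\Sigma$ consist of $0$, $\infty$, the set $z(S)$ and the branch values of $z$ on $C$. Shrinking $P$, we may assume that $z$ is injective on $P$ and that $z(P)$ avoids $\Sigma$. Let $p_0\in P$ maximise $h(z(p))$. Fix a transcendence basis $\mathcal T$ of $k_0/\Qb$, and put
\begin{equation}\label{eta0}
\eta_0=\Bigl\lceil1+h(z(p_0))+\sum_{t\in\mathcal T}h(t)\Bigr\rceil .
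\end{equation}
Then $k_0$ and $z(P)$ lie in $k(\eta_0)$.

Sort the elements of $\Sigma$ outside $\PP(k(\eta_0))$ by the order of magnitude of their heights. This gives $\eta_1,\dots,\eta_m\in{}^*\mathbb N$ with $\eta_{j-1}=o(\eta_j)$, where possibly $m=0$. The sets $\Sigma_j=\Sigma\cap\PP(k(\eta_j))$ satisfy $\Sigma_m=\Sigma$, and
\[
h(\sigma)\asymp\eta_j\qquad(\sigma\in\Sigma_j\setminus\Sigma_{j-1},\ j\ge1).
\]
Let $C_j$ be the largest subcover of $C\to\PP$ which is unramified outside $\Sigma_j$. We have a tower
\[
C=C_m\xrightarrow{\pi_m}C_{m-1}\longrightarrow\cdots\xrightarrow{\pi_1}C_0\longrightarrow C'\xrightarrow{\ z\ }\PP ,
\]
and $C_j$ is defined over $k(\eta_j)$.

Let $V_j$ be the space of rational divisors of degree zero on $C_j$ supported over $\Sigma_j$. Pullback gives inclusions $V_0\subset\dots\subset V_m$. Put $W_0=V_0$, and for $j\ge1$ choose a complement $W_j$ to $V_{j-1}$ in $V_j$. Write
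\[
a=\sum_ja_j,\qquad b=\sum_jb_j,\qquad a_j,b_j\in W_j\otimes{}^*\Q .
\]
We regard $a_j,b_j$ as divisors on $C_j$, and we put
\[
d_j=|a_j|+|b_j|,\qquad\Lambda=\max_jd_j\eta_j .
\]
Since $\mathbf a,\mathbf b\in V_0\otimes\R$, they are the standard parts of $a_0,b_0$. In particular $d_0\asymp1$ and $\eta_0=O(\Lambda)$.

Suppose $z(q)\notin\Sigma$ is a root of unity. Lemma \ref{upper}, applied on each $C_j$, gives $H_a(q,p_0)+H_b(q,p_0)=O(\Lambda)$. The bound is uniform, as these points form an internal set. By \eqref{compare} we get $\mu\le\hgt(p_0)+O(\Lambda)$, and so $\mu=O(\Lambda)$. Using \eqref{compare} again,
\begin{equation}\label{Psmall}
H_a(p,p_0)+H_b(p,p_0)=o(\Lambda)\qquad(p\in P).
\end{equation}

\subsection{N\'eron--Tate heights of the pieces}

For a divisor $e$ of degree zero on $C_j$ with $j\ge1$, put $e^\perp=e-(\deg\pi_j)^{-1}\pi_j^*\pi_{j*}e$. On $C_0$ put $e^\perp=e$. The map $e\mapsto e^\perp$ is an orthogonal projection for the N\'eron--Tate pairing. For rational $0<\eps<1$ define weights
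\[
w_0=\frac{\eps\Lambda}{\eta_0},\qquad w_j=\frac{\Lambda}{\eps\eta_j}\quad(j\ge1).
\]

\begin{lemma}\label{NT}
Let $c\in\{a,b\}$ and $0\le j\le m$.
\begin{enumerate}
\item We have $\|c_j^\perp\|=o(\Lambda/\sqrt{\eta_j})$.
\item There is a constant $A$, independent of $\eps$, such that for all $x,y\in C_j$ with $h(z(y))\le\eta_0$,
\[
|\langle c_j,x-y\rangle|\le\tfrac12w_jh(z(x))+A\eps\Lambda .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\|c\|=0$, Lemma \ref{upper} gives
\[
\|c_0+\dots+c_j\|=O\Bigl(\sum_{l>j}d_l\sqrt{\eta_l}\Bigr)=o(\Lambda/\sqrt{\eta_j}).
\]
Now use that $c_j^\perp=(c_0+\dots+c_j)^\perp$ on $C_j$.

(2) Write $h=h(z(x))$. By (1) and Lemma \ref{upper}(2), $|\langle c_j^\perp,x-y\rangle|$ is at most an infinitesimal multiple of $(\Lambda/\eta_j)(h+\eta_j)$. This settles the case $j=0$. For $j\ge1$ the remaining term is at most
\[
|\langle\pi_{j*}c_j,\pi_{j*}(x-y)\rangle|\le A\frac{\Lambda}{\sqrt{\eta_j}}\sqrt{h+\eta_{j-1}}\le\tfrac14w_j(h+\eta_{j-1})+A^2\eps\Lambda ,
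\]
and $w_j\eta_{j-1}=o(\Lambda)$.
\end{proof}

\begin{lemma}\label{bottom}
Let $x_0,x_1,\dots$ be infinitely many points of $C_0$ with distinct values $z(x_i)\notin\Sigma$. Suppose that $h(z(x_i))\le A\eta_0$ and $H_{a_0}(x_i,x_0)+H_{b_0}(x_i,x_0)=o(\Lambda)$. If $\Lambda\asymp\eta_0$, then $\eta_0$ is infinite, and both $k_0$ and $z(x_0)$ lie in $k^\circ(\eta_0)$.
\end{lemma}

\begin{proof}
By Lemma \ref{NT}(1) we have $\|a_0\|^2,\|b_0\|^2=o(\eta_0)$. So $\eta_0$ is infinite by Lemma \ref{bounded}.

By Lemma \ref{upper}, the estimates for $a_0,b_0$ also hold for their standard parts $\mathbf a,\mathbf b$, and hence for the primitive pair on $C'$. Proposition \ref{descent} shows that $(C',S',x_0)$ is defined over $k^\circ(\eta_0)$. Thus $k_0\subset k^\circ(\eta_0)$. As $(C',S')$ has finitely many automorphisms, every isomorphism between two of its models over $k^\circ(\eta_0)$ is defined over that field. So $z(x_0)\in k^\circ(\eta_0)$.
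\end{proof}

\subsection{Moving the higher coordinates}

For $M\in{}^*\mathbb N$ put
\[
Q_j=\{q\in C_j:z(q)^M=1,\ z(q)\notin\Sigma\},\qquad Q=Q_1\times\dots\times Q_m .
\]
For $x\in C_0\setminus z^{-1}\Sigma$ and $q\in Q$ put
\[
R(x,q)=\sum_{c\in\{a,b\}}\sum_v\Bigl|G_{c_0,v}(x,p_0)+\sum_{j\ge1}G_{c_j,v}(q_j,p_0)\Bigr| .
\]

\begin{lemma}\label{fibres}
There exist an infinite $M$, an infinitesimal $\eps>0$ and a constant $A$ such that the following holds for at least half of the $q\in Q$. There are at least $1/\eps$ points $x\in C_0$, with distinct values $z(x)\notin\Sigma$, such that
\[
h(z(x))\le A\eta_0,\qquad R(x,q)\le A\eps\Lambda .
\]
\end{lemma}

\begin{proof}
For fixed $A$, the existence of some $M\ge1/\eps$ with this property is an internal condition on $\eps$. So it suffices to verify it for every rational $0<\eps<1$. In this proof all constants $A$ are independent of $\eps$.

By Lemma \ref{NT}(2) we are in Situation \ref{sitX}, with $y_j=p_0$ and $\kappa=A\eps\Lambda$. Send each $p\in P$ to $(p,\dots,p)\in\prod_jC_j$. We have $w_0h(z(p))\le\eps\Lambda$, and $w_jh(z(p))=o(\Lambda)$ for $j\ge1$. By \eqref{Psmall} these points satisfy $h_{\ol D}\le A\eps\Lambda$. Proposition \ref{product} gives
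\[
\ol D^{m+2}\le A\eps\Lambda\,D^{m+1}.
\]

Let $\Delta=d_0+w_0\deg(z|_{C_0})$ be the degree of $D$ on the fibres $C_0\times\{q\}$. The divisor $D$ is bounded above by a sum of effective divisors pulled back from the $C_j$. Their degrees are $\Delta$ for $j=0$, and at most $Aw_j$ for $j\ge1$, since $d_j\le w_j$. So $D^{m+1}\le A\Delta w_1\cdots w_m$.

On the other hand, $\ol D^{m+2}\ge w_1\cdots w_m\,\ol D^2\ol E_1\cdots\ol E_m$ by (A2). Therefore
\[
\ol D^2\,\ol E_1\cdots\ol E_m\le A\eps\Lambda\Delta .
\]

The function $z_j^M-1$ is an effective section of $M\ol E_j+\log2$, where the constant is added at infinity. Intersect successively with the divisors of these sections. Discarding unwanted components, which we may do by nefness, we find
\[
\sum_{q\in Q}\bigl(\ol D|_{C_0\times\{q\}}\bigr)^2\le\ol D^2\prod_{j\ge1}(M\ol E_j+\log2).
\]
We have $\#Q\ge(M-\#\Sigma)^m$. So for $M$ large enough, the average of the terms on the left is at most $A\eps\Lambda\Delta$. They are non-negative, so at least half of them are at most $2A\eps\Lambda\Delta$.

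On each such fibre the essential minimum of $h_{\ol D}$ is at most $2A\eps\Lambda$, by (A4). It remains to note that $h_{\ol D}(x,q)\ge R(x,q)+w_0h(z(x))$.
\end{proof}

Fix $M,\eps,A$ as in Lemma \ref{fibres}. We call the tuples $q$ it provides \emph{good}, and we say that the corresponding points $x$ \emph{belong to} $q$.

\begin{lemma}\label{null}
If two good tuples $q,q'$ differ only in the $j$th coordinate, then
\[
H_{a_j}(q_j,q_j')+H_{b_j}(q_j,q_j')=o(\Lambda).
\]
\end{lemma}

\begin{proof}
Let $x$ belong to $q$ and let $x'$ belong to $q'$. By the triangle inequality it suffices to show that $H_{a_0}(x,x')+H_{b_0}(x,x')=o(\Lambda)$. If $\eta_0=o(\Lambda)$, this is Lemma \ref{upper}.

Otherwise $\Lambda\asymp\eta_0$. Any two points belonging to the same tuple are at distance $o(\Lambda)$ for $H_{a_0}+H_{b_0}$. So Lemma \ref{bottom} shows that $k_0$, $z(x)$ and $z(x')$ lie in $k^\circ(\eta_0)$. Lemma \ref{upper} on $C'$ now gives $H_{\mathbf a}(x,x')+H_{\mathbf b}(x,x')=o(\eta_0)$. The same lemma on $C_0$ lets us replace $\mathbf a,\mathbf b$ by $a_0,b_0$.
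\end{proof}

\subsection{The higher levels are negligible}

\begin{proposition}\label{negligible}
For every $j\ge1$ we have $d_j\eta_j=o(\Lambda)$.
\end{proposition}

\begin{proof}
Suppose that $d_j\eta_j\asymp\Lambda$. By averaging, we can fix the other coordinates so that at least half of the elements of $Q_j$ complete them to a good tuple. Lemma \ref{null} then gives infinitely many points $q^{(0)},q^{(1)},\dots\in Q_j$, with distinct values of $z$, such that
\begin{equation}\label{qnull}
H_{a_j}(q^{(i)},q^{(0)})+H_{b_j}(q^{(i)},q^{(0)})=o(\Lambda).
\end{equation}
Choose $c\in\{a,b\}$ with $|c_j|\ge d_j/2$. Let $\mathbf c\in W_j\otimes\R$ be the standard part of $c_j/d_j$; it is non-zero. We will reach a contradiction by showing that $\mathbf c\in V_{j-1}\otimes\R$.

\medskip\noindent\textbf{Step 1: The divisor $\mathbf c$ is supported over $\Sigma_{j-1}$.}
Let $\eps$ again be an arbitrary rational number in $(0,1)$. Apply Proposition \ref{product} to the single curve $C_j$, with scale $\eta_j$, divisors $a_j,b_j$, weight $w_j$, base point $q^{(0)}$ and $\kappa=A\eps\Lambda$. Condition \eqref{nef} holds by Lemma \ref{NT}(2). By \eqref{qnull} the points $q^{(i)}$ have height at most $A\eps\Lambda$.

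Since $\deg D\le Aw_j$, we get $\ol D^2\le A\eps\Lambda w_j$. By (A2) and (A4),
\[
\ol D^2\ge w_j\,\ol D\cdot\ol E_j\ge w_j\sum_s|c_{j,s}|\,h(z(s)).
\]
As $A$ is independent of $\eps$, we conclude that $\sum_s|c_{j,s}|h(z(s))=o(\Lambda)$. If $z(s)\in\Sigma_j\setminus\Sigma_{j-1}$, then $h(z(s))\asymp\eta_j$ and so $c_{j,s}=o(d_j)$.

\medskip\noindent\textbf{Step 2: The divisor $\mathbf c$ comes from a curve of smaller height.}
By Step 1 and Lemma \ref{upper} on $C_{j-1}$, we have $\|\pi_{j*}\mathbf c\|^2=O(\eta_{j-1})$. By Lemmas \ref{NT}(1) and \ref{upper}, we have $\|\mathbf c^\perp\|^2=o(\eta_j)$. Together with \eqref{qnull} and Lemma \ref{upper}, this gives
\[
\|\mathbf c\|^2=o(\eta_j),\qquad H_{\mathbf c}(q^{(i)},q^{(0)})=o(\eta_j).
\]
For the divisor $\dv z$ both quantities vanish. Since $\dv z\in V_0$, it is independent of $\mathbf c$.

Choose a map $\psi\colon C_j\to C''$ over $k(\eta_j)$ along which $(\mathbf c,\dv z)$ is the pullback of a primitive pair, with support $S''$. The points $q^{(i)}$ have infinitely many distinct images. By Proposition \ref{descent}, $(C'',S'',\psi(q^{(0)}))$ is defined over $k^\circ(\eta_j)$.

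\medskip\noindent\textbf{Step 3: The map $\psi$ factors through $C_{j-1}$.}
Put $e=\deg\psi$. As $\dv z$ is a pullback, some scalar multiple $y$ of the norm of $z$ satisfies $\psi^*y=z^e$. The divisor of $y$ is supported on $S''$, and its value at $\psi(q^{(0)})$ is a root of unity. So $y$ is defined over $k^\circ(\eta_j)$, and its branch values lie in $\PP(k^\circ(\eta_j))$.

The subcover of $z\colon C_j\to\PP$ with function field $k(C'')(z)$ is a component of the normalised base change of $y$ along $z\mapsto z^e$. Its branch values therefore lie in $\Sigma_j\cap\PP(k^\circ(\eta_j))=\Sigma_{j-1}$. By definition of $C_{j-1}$ we get $k(C'')\subset k(C_{j-1})$.

Thus $\mathbf c$ is pulled back from $C_{j-1}$. By Step 1 it lies in $V_{j-1}\otimes\R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{negligible} we have $\Lambda=d_0\eta_0\asymp\eta_0$. For $p\in P$ and $c\in\{a,b\}$, equation \eqref{Psmall} and Lemma \ref{upper} give
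\[
H_{c_0}(p,p_0)\le H_c(p,p_0)+\sum_{j\ge1}H_{c_j}(p,p_0)=o(\Lambda).
\]
By Lemma \ref{bottom}, $\eta_0$ is infinite and both $k_0$ and $z(p_0)$ lie in $k^\circ(\eta_0)$. Then \eqref{eta0} says that $\eta_0=o(\eta_0)$, a contradiction.
\end{proof}

\section{Deducing the statements over $\mathbb C$}

\begin{proof}[Proof of Corollary \ref{gcd}]
Suppose there are $N+1$ points at which $u_1,u_2$ are both roots of unity. The curve, the set $S$, the units and these points are defined over a finitely generated $\Qb$-algebra. Specialise at a general closed point. The curve stays smooth, the marked points stay distinct, and the coefficients of $\dv u_1$ and $\dv u_2$ are unchanged. So the units remain independent. We obtain $N+1$ points with $\hgt(p)=0$, contradicting Theorem \ref{main}.

If $u_1(p)=1$, then $\operatorname{ord}_p(u_1-1)=1+\operatorname{ord}_p(du_1/u_1)$. The form $du_1/u_1$ is a non-zero section of $\Omega_C(S)$, and so has at most $\chi$ zeros. This gives the bound on the sum.
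\end{proof}

\begin{proof}[Proof of Corollary \ref{torus}]
Write the normalisation of $Z$ as $C\setminus S$. As $Z$ is not a translate of a subtorus, two of the coordinates restrict to independent units $u_1,u_2$. The bound on torsion points follows from Corollary \ref{gcd}.

The multiplicity of $Z$ at a point $y$ is the sum, over the points $p$ of $C$ above $y$, of the least order at $p$ of a function vanishing at $y$. It is therefore bounded by the sum in Corollary \ref{gcd} for the units $u_1/u_1(y)$ and $u_2/u_2(y)$.
\end{proof}

\end{document}
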